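\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\D}{\mathbb D}
\newcommand{\cF}{\mathcal F}\newcommand{\cM}{\mathcal M}\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}\newcommand{\fz}{\mathfrak z}\newcommand{\sH}{\mathsf H}
\newcommand{\sk}{\mathsf k}\newcommand{\tp}{{}^t}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Or}{O}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Gal}{Gal}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
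\title{CM values of theta lifts of genus two and the dilogarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theta lift of a weakly holomorphic modular form is the logarithm of a Borcherds product. We show that in genus two the logarithm is replaced by the Bloch--Wigner dilogarithm. The inputs are Siegel cusp forms divided by Igusa's form $\chi_5$, and the CM values of their lifts are linear combinations of dilogarithms of algebraic numbers. We obtain a canonical map from Siegel modular forms of weight two onto the rational Bloch group of the ring class fields of an imaginary quadratic field. It turns Petersson products with binary theta series into Borel regulators.
\end{abstract}
\maketitle

\section{Introduction}

CM values of regularized theta lifts of weakly holomorphic modular forms are logarithms of algebraic numbers \cite{Bo}. Their averages were computed by Schofer \cite{Sch} and Bruinier--Yang \cite{BY}. Duke--Li \cite{DL}, Viazovska \cite{Vi} and Ehlen \cite{Eh} showed that the individual values are governed by forms of weight one. In effect, weakly holomorphic forms of weight one map to the multiplicative group of a class field, and cusp forms map to units.

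We show that this picture continues from $K_1$ to $K_3$ if one raises the genus. The poles of a Siegel modular form along the diagonal take over the role of the poles at the cusp, and the residue along the diagonal becomes the differential $[a]\mapsto a\wedge(1-a)$ of the Bloch complex.

\subsection{Setup and notation}
Let $(V,Q)$ be a rational quadratic space of type $(2,n)$, with $(x,x)=2Q(x)$. Let $\D_V$ be the Grassmannian of oriented positive definite planes in $V(\R)$. We regard Schwartz functions on $V(\A_f)^g$ as functions on $V^g$. Their space $S(V^g)$ is the union of the group rings $\C[(L'/L)^g]$ over the even lattices $L\subset V$. It carries the Weil representation $\rho_V$ of the metaplectic cover of $\Sp_{2g}(\Z)$. Each of our modular forms takes values in one of these group rings.

For $x\in V^g$ put $Q(x)=\frac12((x_i,x_j))_{i,j}$. For $z\in\D_V$ and $\tau=u+iv$ in the Siegel upper half-space $\mathbb H_g$ put
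\[
e_z(\tau,x)=e\bigl(-\tr(Q(x_z)\bar\tau+Q(x_{z^\perp})\tau)\bigr),\qquad e(t)=e^{2\pi it}.
\]
Borcherds' lift of a weakly holomorphic form $f$ of weight $1-n/2$ is
\[
\Phi_1(z,f)=\int^{\rm reg}_{\SL_2(\Z)\backslash\mathbb H}\ \sum_{x\in V}f(\tau)(x)\,e_z(\tau,x)\,\frac{du\,dv}{v}.
\]

Now let $g=2$. Igusa's cusp form $\chi_5$ of weight $5$ vanishes exactly on the translates of the diagonal $\tau_{12}=0$, to order one. Let $\cM(V)$ be the space of meromorphic Siegel modular forms $F$ of weight $2-n/2$ and representation $\rho_V$ such that $\chi_5F$ is a cusp form. Let $\cM(V,\Q)$ consist of those $F$ for which $\chi_5F$ has rational Fourier coefficients.

For $x\in V^2$ let $\delta_z(x)$ be the oriented area of the parallelogram spanned by the projections of $x_1,x_2$ to $z$. We define
\begin{equation}\label{eq:lift}
\Phi(z,F)=\lim_{T\to\infty}\int_{\cF_T}\ \sum_{x\in V^2}F(\tau)(x)\,\delta_z(x)\,e_z(\tau,x)\,\frac{du\,dv}{\det v}.
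\end{equation}
Here $du\,dv=\prod_{i\le j}du_{ij}dv_{ij}$, and $\cF_T$ is the part $v_{22}\le T$ of Siegel's fundamental domain $\cF$. The existence of the limit is part of each statement below. For $h\in\Or_V(\A_f)$ we define $\Phi(z,h,F)$ by replacing $F(\tau)(x)$ with $F(\tau)(h^{-1}x)$.

\subsection{The dilogarithm as a theta lift}
Consider the lattice
\[
\Lambda=II_{2,2}\oplus D_4(-1)\oplus E_8(-1)
\]
of type $(2,14)$, and put $W=\Lambda\otimes\Q$. Let $\mu_1,\mu_2,\mu_3$ be the nonzero cosets in $\Lambda'/\Lambda$ and $\phi_1,\phi_2,\phi_3$ their characteristic functions. Let $Z_i\subset\D_W$ be the union of the divisors $x^\perp$ with $x\in\mu_i$ and $(x,x)=-1$. Put $Z=Z_1\cup Z_2\cup Z_3$ and
\[
F_0=\varphi_0/\chi_5,\qquad \varphi_0=\phi_1\wedge\phi_2+\phi_2\wedge\phi_3+\phi_3\wedge\phi_1,
\]
where $a\wedge b=a\otimes b-b\otimes a$. We write $D(a)=\operatorname{Im}\operatorname{Li}_2(a)+\arg(1-a)\log|a|$ for the Bloch--Wigner dilogarithm.

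\begin{theorem}\label{thm:A}
There is a unique modular function $\lambda$ on $\D_W$ with divisor $Z_1-Z_3$ and value $1$ on $Z_2$. It is defined over $\Q$, and both $\lambda$ and $1-\lambda$ are Borcherds products. For all $z\in\D_W$ we have
\[
\Phi(z,F_0)=\frac2\pi\,D(\lambda(z)),
\]
where the right-hand side is read as $0$ for $z\in Z$.
\end{theorem}

This one formula determines the lift on all orthogonal Shimura varieties of dimension at most three, at every level.

\begin{theorem}\label{thm:B}
Let $n\le3$ and $F\in\cM(V,\Q)$. There are finitely many isometric embeddings $\iota:V\to W$ and numbers $c_\iota\in\Q$ such that
\[
\Phi(z,F)=\frac2\pi\sum_\iota c_\iota\,D(\lambda(\iota z))\qquad\text{for all }z\in\D_V.
\]
\end{theorem}

\subsection{CM values and the Bloch group}
Let $U\subset V$ be a rational positive definite plane, and let $z_U$ be $U(\R)$ with a fixed orientation. Let $\sk=\Q(\sqrt{-\det U})$, and let $\sH\subset\C$ be the union of the ring class fields of $\sk$. Class field theory gives an isomorphism
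\[
\SO_U(\Q)\backslash\SO_U(\A_f)\to\Gal(\sH/\sk),\qquad h\mapsto\sigma(h).
\]
We normalize it so that Shimura reciprocity reads $[z_U,1]^{\sigma(h)}=[z_U,h]$.

\begin{theorem}\label{thm:C}
Let $n$ be arbitrary and $F\in\cM(V,\Q)$. There are finitely many $c_j\in\Q$ and CM values $a_j\in\sH\setminus\{0,1\}$ of $\lambda$ such that
\[
\Phi(z_U,h,F)=\frac2\pi\sum_jc_j\,D\bigl(a_j^{\sigma(h)}\bigr)\qquad\text{for all }h\in\SO_U(\A_f).
\]
\end{theorem}

For a field $k$, let $\cP(k)$ be the $\Q$-vector space on symbols $[a]$, $a\in k\setminus\{0,1\}$, modulo the five-term relation. The rational Bloch group $\cB(k)$ is the kernel of
\[
\mathrm d:\cP(k)\to{\textstyle\bigwedge^2}(k^\times\otimes\Q),\qquad [a]\mapsto a\wedge(1-a).
\]
For $F\in\cM(V)$ put $\res F=\lim_{\tau_{12}\to0}2\pi i\tau_{12}F$. In Section \ref{sec:bloch} we define a $\Q$-vector space $M(U)$ of weakly holomorphic forms of weight one, with $\res\cM(U,\Q)\subset\bigwedge^2M(U)$. We also define a linear map $\psi:M(U)\to\sH^\times\otimes\Q$ with $\Phi_1(z_U,f)=-4\log|\psi(f)|$. The numbers $\psi(f)$ are CM values of Borcherds products, as studied in \cite{Vi,Eh}.

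\begin{theorem}\label{thm:D}
Let $V=U$. There is a unique linear map $\xi:\cM(U,\Q)\to\cP(\sH)$ such that
\begin{enumerate}
\item $\Phi(z_U,h,F)=\frac2\pi D(\xi(F)^{\sigma(h)})$ for all $h\in\SO_U(\A_f)$, and
\item $\mathrm d\,\xi(F)=(\bigwedge^2\psi)(\res F)$.
\end{enumerate}
It maps the holomorphic forms in $\cM(U,\Q)$ onto $\cB(\sH)\cong K_3(\sH)\otimes\Q$. In particular, every element of $\cB(\sH)$ is a rational linear combination of CM values of the single function $\lambda$.
\end{theorem}

For holomorphic $F$, the left-hand side of (1) is the Petersson product of $F$ with the theta series $\sum_x\delta_{z_U}(x)e(\tr Q(x)\tau)$ of weight two. So these Petersson products are Borel regulators, just as Petersson products with theta series of weight one are Dirichlet regulators.

To prove Theorem \ref{thm:A} we differentiate in $z$. The integrand becomes exact away from the diagonal, and Stokes' theorem leaves products of two lifts of genus one. The other theorems follow from a seesaw identity, once we know that every $F$ is a sum of contractions of $F_0$ with theta series. This holds because the character of $\chi_5$ is a cuspidal representation of $\Sp_4(\mathbb F_2)$.

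We comment on the relation to earlier work. Realizing a lift in type $(2,0)$ as a CM value on a larger space is the idea of \cite{Vi} and \cite{Eh}. It was later applied to higher Green functions \cite{BEY,Li}, whose CM values are again logarithms; see \cite{Du} for the corresponding relations between cycles. Genus two integrals of meromorphic Siegel forms occur in string theory. Bossard, Cosnier-Horeau and Pioline \cite{BCP} found that poles on the diagonal produce source terms that are quadratic in lifts of genus one, and we use the same mechanism. Ma \cite{Ma2} recently built a Gersten-type complex from Borcherds products and asked for Steinberg relations between them. Corollary \ref{cor:K2} attaches such a relation to every $F\in\cM(V,\Q)$ for $1\le n\le3$.

Generators of $K_3\otimes\Q$ for abelian extensions of $\sk$, and their relation to $L$-values, are known by other methods; see Deninger \cite{De} and, for explicit dilogarithms, Levin \cite{Le}. We obtain no new case of Beilinson's conjectures. Poles of higher order along the diagonal are not treated, nor is the conjecture of Duke and Li for shadows that are not dihedral.

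\section{Preliminaries}

\subsection{Theta series}
For $z\in\D_V$ with oriented orthonormal basis $e_1,e_2$ put $\fz=e_1+ie_2$. The map $z\mapsto\C\fz$ defines the complex structure of $\D_V$. For $x\in V^2$ let $s=(x,\fz)\in\C^2$, a column vector, and put $v[s]=\tp s\,v\,\bar s$. Then
\begin{equation}\label{eq:ez}
\delta_z(x)=\operatorname{Im}(\bar s_1s_2),\qquad e_z(\tau,x)=e(-\tr Q(x)\tau)\,e^{-2\pi v[s]}.
\end{equation}
For a polynomial $P$ write $\vartheta(\tau,\varphi;P)=\sum_x\varphi(x)P(x)e_z(\tau,x)$. Let $Y\in z^\perp\otimes\C$ and $w=(x,Y)\in\C^2$. The polynomials $\delta_z$ and $w\,\tp\bar s$ are pluriharmonic. Hence, if $\gamma$ has automorphy factor $J=C\tau+D$, then by \cite{KV}
\begin{align}
\vartheta(\gamma\tau,\rho_V(\gamma)\varphi;\delta_z)&=\det(J)^{n/2}\det(\bar J)^2\,\vartheta(\tau,\varphi;\delta_z),\label{eq:tr1}\\
\vartheta(\gamma\tau,\rho_V(\gamma)\varphi;w\,\tp\bar s)&=\det(J)^{n/2}\det(\bar J)\;J\,\vartheta(\tau,\varphi;w\,\tp\bar s)\,\tp\bar J.\label{eq:tr2}
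\end{align}
By \eqref{eq:tr1}, the integrand of \eqref{eq:lift} is invariant under $\Sp_4(\Z)$.

Let $\iota:V\to V_1$ be an isometric embedding with negative definite orthogonal complement $N$. The \emph{contraction} of a form $F$ with values in $S(V_1^g)$ is
\[
F_\iota(\tau)(x)=\sum_{y\in N^g}F(\tau)(\iota x+y)\,e(-\tr Q(y)\tau).
\]
Contraction commutes with the slash operators for $\rho_{V_1}$ and $\rho_V$, and it raises the weight by $\frac12\dim N$. We have the seesaw identities
\begin{equation}\label{eq:seesaw}
\Phi_1(z,f_\iota)=\Phi_1(\iota z,f),\qquad \Phi(z,F_\iota)=\Phi(\iota z,F),
\end{equation}
because in each case the two integrands are equal.

\subsection{Borcherds products}\label{sec:bo}
Let $n\ge3$. Let $f$ be weakly holomorphic of weight $1-n/2$ for the lattice $L$, with integral coefficients $c(m,x)$. By \cite[Theorem 13.3]{Bo}, on each component of $\D_V$ there is a meromorphic modular form $\Psi(f)$ for the discriminant kernel of $L$. It has weight $k=c(0,0)/2$, a multiplier of finite order, and divisor $\frac12\sum_{Q(x)<0}c(Q(x),x)\,x^\perp$. Up to constants it is multiplicative in $f$. If $k=0$, then $\Phi_1(z,f)=-4\log|\Psi(f)(z)|$ away from the divisors $x^\perp$ that occur in this sum.

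We view $\Psi(f)$ as a homogeneous function of $\fz$. Let $\ell\in L$ be isotropic with $(\ell,L)=\Z$. Near the cusp $\ell$ we have
\begin{equation}\label{eq:prod}
\Psi(f)=C\,(\ell,\fz)^{-k}\,\mathbf e_\varrho\prod_{x>0}(1-\mathbf e_x)^{c(Q(x),x)},\qquad \mathbf e_x=e\bigl((x,\fz)/(\ell,\fz)\bigr).
\end{equation}
Here $x$ runs over the elements of $(L'\cap\ell^\perp)/\Z\ell$ that are positive on a Weyl chamber, and the Weyl vector $\varrho\in\ell^\perp$ is rational.

We also use the quasi-pullback formula \cite{Ma1}. Let $\iota:V'\to V$ be the inclusion of a subspace of type $(2,n')$ with $n'\ge3$. Divide $\Psi(f)$ by the powers of the linear forms $(y,\fz)$, $y\perp V'$, that occur in its divisor, and restrict to $\D_{V'}$. The result is a nonzero constant times $\Psi(f_\iota)$.

\subsection{Igusa's cusp form}
The form $\chi_5$ transforms with the sign character $\sgn$ of $\Sp_4(\mathbb F_2)\cong S_6$. This character equals $(-1)^{b_{11}+b_{12}+b_{22}}$ on the translation by $b$. On each factor of $\SL_2(\Z)\times\SL_2(\Z)$ it is the character of $\eta^{12}$. Put $q_j=e(\tau_{jj})$ and $r=e(\tau_{12})$. We normalize $\chi_5$ as in \cite{GN}, so that
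\begin{equation}\label{eq:FJ}
\chi_5=q_2^{1/2}\,\eta(\tau_{11})^9\,\theta(\tau_{11},\tau_{12})\,\bigl(1-\phi_{0,1}(\tau_{11},\tau_{12})\,q_2+\dots\bigr).
\end{equation}
Here $\theta=q_1^{1/8}(r^{1/2}-r^{-1/2})\prod_{j\ge1}(1-q_1^j)(1-q_1^jr)(1-q_1^jr^{-1})$, and $\phi_{0,1}=r+10+r^{-1}+O(q_1)$ is the weak Jacobi form of weight $0$ and index $1$. Near the diagonal,
\begin{equation}\label{eq:diag}
\chi_5=2\pi i\tau_{12}\,\eta(\tau_{11})^{12}\eta(\tau_{22})^{12}+O(\tau_{12}^3).
\end{equation}
On $\cF$ we have $0\le2v_{12}\le v_{11}\le v_{22}$ and $v_{11}\ge\sqrt3/2$. Put
\[
p_1=v_{11}-v_{12},\quad p_2=v_{22}-v_{12},\quad p_3=v_{12},\quad \kappa(\tau)=\max(1,|\tau_{12}|^{-1}).
\]
By \cite[Proposition 5.6]{HP}, we have on $\cF$
\begin{equation}\label{eq:HP}
|\chi_5(\tau)|^{-1}\ll\kappa(\tau)\,e^{\pi(p_1+p_2+p_3)}.
\end{equation}

\subsection{The Bloch group}\label{sec:borel}
The function $D$ respects the five-term relation. It satisfies $D(1/a)=D(\bar a)=-D(a)$ and
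\begin{equation}\label{eq:dD}
i\,\partial D(a)=\log|a|\ \partial\log|1-a|-\log|1-a|\ \partial\log|a|.
\end{equation}
Let $k$ be a number field with $r_2$ complex places. By theorems of Bloch, Borel and Suslin, $\cB(k)\cong K_3(k)\otimes\Q$, and the values of $D$ at these places give an isomorphism $\cB(k)\otimes\R\cong\R^{r_2}$; see \cite{Su,Za}. It follows that $\cB(k')^{\Gal(k'/k)}=\cB(k)$ for a Galois extension $k'/k$.

\section{The theta lift of $1/\chi_5$}

\subsection{A three-term relation}
In $\Lambda'/\Lambda$ we have $Q(\mu_i)=\frac12$, and $(\mu_i,\mu_j)=\frac12$ for $i\ne j$. The signature of $\Lambda$ is $4$ modulo $8$. Both standard generators of $\SL_2(\Z)$ therefore act by $-1$ on $\phi_i-\phi_j$. Hence
\[
f_1=\eta^{-12}(\phi_1-\phi_3),\qquad f_2=\eta^{-12}(\phi_2-\phi_3)
\]
are weakly holomorphic of weight $-6$ for $\Lambda$. The vector $\varphi_0=(\phi_1-\phi_3)\wedge(\phi_2-\phi_3)$ transforms by $\sgn$ under $\SL_2(\Z)\times\SL_2(\Z)$ and under the translations, and these generate $\Sp_4(\Z)$. So $F_0$ is modular of weight $-5$ for $\rho_W$. By \eqref{eq:diag},
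\begin{equation}\label{eq:res}
\res F_0=f_1\wedge f_2.
\end{equation}

For $x\in\mu_i$ with $(x,x)=\pm1$, the reflection $\sigma_x$ preserves $\Lambda$, fixes $\mu_i$ and interchanges the other two cosets. In particular $\sigma_x\varphi_0=-\varphi_0$.

\begin{proposition}\label{prop:lambda}
The function $\lambda$ of Theorem \ref{thm:A} exists, is unique and is defined over $\Q$. Outside $Z$ we have
\[
\Phi_1(z,f_1)=-4\log|\lambda(z)|,\qquad\Phi_1(z,f_2)=-4\log|1-\lambda(z)|.
\]
\end{proposition}

\begin{proof}
We work on one component of $\D_W$. Let $\Gamma$ be its stabilizer in the discriminant kernel of $\SO(\Lambda)$. Since $\Lambda$ contains $II_{2,2}\oplus E_8(-1)$, the group $\Gamma$ is perfect \cite[Theorem 1.7]{GHS}. So $\Psi_i=\Psi(f_i)$ is $\Gamma$-invariant, and its divisor is $Z_i-Z_3$.

Let $x^\perp$ be a component of $Z_2$. Then $\sigma_xf_1=-f_1$, so $|\Psi_1\circ\sigma_x|=|\Psi_1|^{-1}$. Thus $\Psi_1$ has absolute value $1$ on $x^\perp$ and is constant there. By Eichler's criterion \cite[Proposition 3.3]{GHS}, $\Gamma$ permutes the components of $Z_2$ transitively, so the constant is the same for all of them. Dividing $\Psi_1$ by it, we obtain $\lambda$.

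The function $(1-\lambda)/\Psi_2$ is holomorphic, hence constant by the Koecher principle. On $Z_1$ we have $\lambda=0$ and, as above, $|\Psi_2|=1$. So this constant has absolute value $1$, which gives the two formulas.

Uniqueness also follows from the Koecher principle. It shows that $\lambda$ descends to the Shimura variety of $\SO_W$ whose level is the adelic discriminant kernel $K_\Lambda$. The $Z_i$ are defined over $\Q$ on the canonical model \cite{Ku}, so by uniqueness $\lambda$ is too.
\end{proof}

We used here that $\SO_W(\A_f)=\SO_W(\Q)K_\Lambda$, by strong approximation. The same holds for $\Or_W$, since the reflection in a root of $\Lambda$ acts trivially on $\Lambda'/\Lambda$.

\subsection{Convergence}
Let $\|x\|_z^2=(x_z,x_z)-(x_{z^\perp},x_{z^\perp})$. For $x\in\Lambda'\setminus\Lambda$ the integer $(x,x)$ is odd, so $\|x\|_z\ge1$. Let $\D^\circ$ be the set of $z$ for which all these inequalities are strict. Equality requires $x\perp z$ or $x\in z$. Hence $\D^\circ$ is open and dense, is disjoint from $Z$, and meets each component of $\D_W$ in a connected set.

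\begin{lemma}\label{lem:conv}
\begin{enumerate}
\item Let $P$ be a polynomial. Locally uniformly for $z\in\D^\circ$, there is $c>0$ such that $\sum_x|F_0(\tau)(x)P(x)e_z(\tau,x)|\ll\kappa(\tau)e^{-cv_{22}}$ on $\cF$.
\item The limit defining $\Phi(z,F_0)$ is locally uniform on $\D_W\setminus Z$.
\item For $z\in Z$ the integrand of $\Phi(z,F_0)$ vanishes identically.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\varphi_0(x)\neq0$, then $x_1$, $x_2$ and $x_3=x_1+x_2$ all lie in $\Lambda'\setminus\Lambda$. We have $|e_z(\tau,x)|=\exp(-\pi\sum_ip_i\|x_i\|_z^2)$. So \eqref{eq:HP} gives
\begin{equation}\label{eq:term}
|F_0(\tau)(x)e_z(\tau,x)|\ll\kappa(\tau)\exp\Bigl(-\pi\sum_{i=1}^3p_i\bigl(\|x_i\|_z^2-1\bigr)\Bigr).
\end{equation}
Since $p_1\ge\sqrt3/4$, $p_2\ge v_{22}/2$ and $p_3\ge0$, this proves (1).

For (2), note that $\kappa$ is locally integrable. If $z\notin Z$ and $(x_2,x_2)\ne1$, then $\|x_2\|_z>1$, and these terms are bounded as in (1). Consider the terms with $(x_2,x_2)=1$. For large $v_{22}$, the only condition on $u_{22}$ in $\cF$ is $|u_{22}|\le\frac12$. Integration over $u_{22}$ replaces $1/\chi_5$ by its Fourier--Jacobi term in $q_2^{1/2}$. By \eqref{eq:FJ} this term is $q_2^{1/2}\phi_{0,1}/(\eta^9\theta)$. On $\cF$ we have $|\phi_{0,1}|\ll e^{2\pi p_3}$ and $|\eta^9\theta|^{-1}\ll\kappa(\tau)e^{\pi p_1}$. So the bound \eqref{eq:term} improves by the factor $e^{-2\pi p_2}$, which proves (2).

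If $z\in Z$, then some $\sigma_x$ fixes $z$ pointwise and sends $\varphi_0$ to $-\varphi_0$. This proves (3).
\end{proof}

\subsection{A differential equation}
Write $M^\#$ for the adjugate of a $2\times2$ matrix $M$. For $s,w\in\C^2$ define differential forms on the cone of positive definite matrices $v$ by
\begin{gather*}
\omega(s)=\operatorname{Im}(\bar s_1s_2)\,e^{-2\pi v[s]}\,\frac{dv_{11}\wedge dv_{12}\wedge dv_{22}}{\det v},\\
\beta(s,w)=\tp w\,B\,\bar s\;e^{-2\pi v[s]},\qquad B=\frac{v\,(dv)^\#\wedge dv}{\det v}.
\end{gather*}

\begin{lemma}\label{lem:local}
We have $d\beta(s,w)=2i\,\frac{\partial}{\partial t}\,\omega(s+tw)|_{t=0}$, where $\partial/\partial t$ is the holomorphic derivative.
\end{lemma}

\begin{proof}
Both sides are invariant under $(v,s,w)\mapsto(\tp gvg,g^{-1}s,g^{-1}w)$ for $g\in\mathrm{GL}_2(\R)$. So it suffices to check the identity at $v=1$. Put $a=dv_{11}$, $b=dv_{12}$, $c=dv_{22}$, and omit the wedge signs. At $v=1$ we have $d(v/\det v)=-(dv)^\#$, and therefore
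\[
B=\begin{pmatrix}-ac&-2bc\\2ab&ac\end{pmatrix},\qquad dB=-(dv)^\#\wedge B=abc\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Put $\delta=\operatorname{Im}(\bar s_1s_2)$. From $d(v[s])=|s_1|^2a+(s_1\bar s_2+\bar s_1s_2)b+|s_2|^2c$ we get $d(v[s])\wedge B\bar s=2i\delta\,\bar s\,abc$. Hence
\[
d\beta=\bigl(\bar s_1w_2-w_1\bar s_2-4\pi i\delta\;\tp w\bar s\bigr)\,e^{-2\pi v[s]}\,abc.
\]
Since $2i\delta=\bar s_1s_2-s_1\bar s_2$, this is the right-hand side.
\end{proof}

\begin{proposition}\label{prop:de}
Put $\Phi=\Phi(\cdot,F_0)$ and $P_i=\Phi_1(\cdot,f_i)$. On $\D^\circ$ we have
\[
8\pi i\,\partial\Phi=P_1\,\partial P_2-P_2\,\partial P_1.
\]
\end{proposition}

\begin{proof}
Fix $z\in\D^\circ$ and $Y\in z^\perp\otimes\C$. Let $\partial$ be the holomorphic derivative at $t=0$ along a curve $\fz+tY+O(|t|^2)$. Along this curve $s=(x,\fz)$ becomes $s+tw+O(|t|^2)$, with $w=(x,Y)$. Put $h_x(\tau)=F_0(\tau)(x)e(-\tr Q(x)\tau)$ and
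\[
\Omega=\sum_xh_x\,d\tau_{11}\wedge d\tau_{12}\wedge d\tau_{22}\wedge\beta(s,w).
\]

We first show that $\Omega$ is invariant under $\Sp_4(\Z)$. In $\Omega$ we may replace $dv$ by $\frac i2d\bar\tau$. Under $\gamma$ we have $v\mapsto\tp J^{-1}v\bar J^{-1}$ and $d\bar\tau\mapsto\tp\bar J^{-1}d\bar\tau\,\bar J^{-1}$. Hence
\[
B\mapsto\det(J)\det(\bar J)^{-1}\;\tp J^{-1}B\,\bar J^{-1}.
\]
Together with \eqref{eq:tr2} for $n=14$, this produces the factor $\det(J)^8$. It cancels the factors $\det(J)^{-5}$ from $F_0$ and $\det(J)^{-3}$ from $d\tau_{11}\wedge d\tau_{12}\wedge d\tau_{22}$.

By Lemma \ref{lem:conv}(1), the form $\Omega$ is locally integrable, and $\Omega$ and $d\Omega$ decay exponentially on $\cF$. Take invariant cutoff functions whose gradients are bounded in the complete Siegel metric. Stokes' theorem then shows that the current $d\Omega$ has integral zero over $\Sp_4(\Z)\backslash\mathbb H_2$.

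Write $\beta=b_1\,dv_{12}dv_{22}+b_2\,dv_{11}dv_{22}+b_3\,dv_{11}dv_{12}$. The density of $-d\Omega$ with respect to $du\,dv$ is the distribution
\[
-2i\sum_x\Bigl(\frac{\partial(h_xb_1)}{\partial\bar\tau_{11}}-\frac{\partial(h_xb_2)}{\partial\bar\tau_{12}}+\frac{\partial(h_xb_3)}{\partial\bar\tau_{22}}\Bigr).
\]
By \eqref{eq:ez} and Lemmas \ref{lem:conv}(1) and \ref{lem:local}, its regular part has integral $2i\,\partial\Phi$.

The singular part comes from the identity $\partial(1/\tau_{12})/\partial\bar\tau_{12}=\pi\delta_0$. The translates of the diagonal are pairwise disjoint. The stabilizer of the diagonal in $\Sp_4(\Z)/\pm1$ is generated by $\SL_2(\Z)\times\SL_2(\Z)$ and the interchange of the two factors. It contains the involution $\tau_{12}\mapsto-\tau_{12}$. The interchange and the involution each contribute a factor $\frac12$, and we obtain
\begin{equation}\label{eq:stokes}
2i\,\partial\Phi+\frac14\int_{(\SL_2(\Z)\backslash\mathbb H)^2}\sum_x(\res h_x)\,b_2\;du_{11}dv_{11}\,du_{22}dv_{22}=0.
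\end{equation}
On the diagonal,
\[
b_2=\Bigl(\frac{w_2\bar s_2}{v_{11}}-\frac{w_1\bar s_1}{v_{22}}\Bigr)e^{-2\pi(v_{11}|s_1|^2+v_{22}|s_2|^2)}.
\]
On $\D^\circ$ the integrals $P_i$ converge absolutely, and
\[
\partial P_i=-2\pi\int_{\SL_2(\Z)\backslash\mathbb H}\sum_{x\in W}f_i(\tau)(x)\,(x,Y)\,\overline{(x,\fz)}\,e_z(\tau,x)\,du\,dv.
\]
By \eqref{eq:res}, the integral in \eqref{eq:stokes} therefore equals $-\frac1\pi(P_1\partial P_2-P_2\partial P_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The substitution $\tau\mapsto-\bar\tau$ shows that $\Phi$ is real. By Propositions \ref{prop:lambda} and \ref{prop:de} and by \eqref{eq:dD}, the function $\Phi-\frac2\pi D(\lambda)$ is constant on each component of $\D^\circ$. Let $x^\perp$ be a component of $Z_2$. The reflection $\sigma_x$ preserves the components of $\D^\circ$, sends $\Phi$ to $-\Phi$, and sends $\lambda$ to $1/\lambda$. So the constant is $0$. The formula extends to $\D_W\setminus Z$ by Lemma \ref{lem:conv}(2), and it holds on $Z$ by Lemma \ref{lem:conv}(3).
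\end{proof}

\section{Arbitrary input forms and their CM values}

For an embedding $\iota:V\to W$ we write $F_{0,\iota}$ and $f_{i,\iota}$ for the contractions of $F_0$ and $f_i$. We call $\iota$ \emph{proper} if $\iota(\D_V)\not\subset Z$. If $\iota$ is not proper, then some reflection $\sigma_x$ with $\sigma_x\varphi_0=-\varphi_0$ fixes $\iota V$ pointwise, and so $F_{0,\iota}=0$.

\subsection{Cusp forms as theta series}
The following form of the basis problem is proved by the pullback method of Garrett and B\"ocherer \cite{Boe}.

\begin{lemma}\label{lem:basis}
Let $N$ be a positive definite rational quadratic space of dimension $m\ge11$. Every cusp form of genus two and weight $m/2$ for a congruence subgroup $\Gamma$ has the form $\sum_{y\in N^2}\varphi(y)e(\tr Q(y)\tau)$ with $\varphi\in S(N^2)$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma=\Sp_4(\Q)\cap\prod_pK_p$ is a principal congruence subgroup of sufficiently divisible level. Consider the Siegel Eisenstein series of genus four and weight $m/2$ attached to the character of $N$. As $m>10$, they converge absolutely. For the same reason the local degenerate principal series are irreducible, so each of their sections comes from a Schwartz function on $N(\Q_p)^4$. See \cite{KR}, and \cite[\S7]{GI} for both parities of $m$. By the Siegel--Weil formula \cite{We}, all these Eisenstein series are theta series of $N$. Their restrictions to $\mathbb H_2\times\{-\bar\tau'\}$ are then theta series of $N$ of genus two.

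The terms of such an Eisenstein series are indexed by the Lagrangians in the doubled symplectic space. The graphs of the elements of $K_p$ form a compact open $K_p\times K_p$-orbit of Lagrangians over $\Q_p$. Let $\Sigma$ be a finite set of primes containing those that divide the level. For $p\in\Sigma$ take the $K_p\times K_p$-invariant section supported on this orbit, with value $1$ at the base point. For $p\notin\Sigma$ take the spherical section. Let $E_\Sigma(\tau)$ be the restriction of the resulting series. It is modular for $\Gamma$.

Enlarging $\Sigma$ deletes terms from an absolutely convergent series. In the limit only the graphs of the elements of $\Gamma$ remain. So $E_\Sigma$ converges to a nonzero multiple of
\[
\sum_{\gamma\in\Gamma}\det(\tau-\bar\tau')^{-m/2}\big|_{m/2}\gamma,
\]
which is the reproducing kernel for cusp forms \cite[\S6]{Kl}. The theta series that are modular for $\Gamma$ form a finite-dimensional space, so the limit is a theta series. As $\tau'$ varies, these kernels span the cusp forms.
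\end{proof}

\subsection{The sign character in the Weil representation}
\begin{lemma}\label{lem:howe}
The subspace of $S(W^2)$ on which $\Sp_4(\Z)$ acts by $\sgn$ is spanned by the vectors $\gamma\varphi_0$ with $\gamma\in\Or_W(\Q)$.
\end{lemma}

\begin{proof}
By strong approximation we may replace $\Sp_4(\Z)$ by $\Sp_4(\hat\Z)$ and $\Or_W(\Q)$ by $\Or_W(\A_f)$. The assertion is then local.

For odd $p$ it says that the $\Sp_4(\Z_p)$-invariants are generated under $\Or_W(\Q_p)$ by the characteristic function of the self-dual lattice $\Lambda_p^2$. This is a theorem of Howe; see \cite{Ho} and \cite[Chapitre 5]{MVW}.

Let $p=2$. The unipotent radical of each proper parabolic subgroup of $\Sp_4(\mathbb F_2)$ contains a transvection, and $\sgn$ is $-1$ on transvections. So $\sgn$ is a cuspidal representation of $\Sp_4(\mathbb F_2)$. Its compact induction $\pi$ from $\Sp_4(\Z_2)$ to $\Sp_4(\Q_2)$ is therefore irreducible and supercuspidal \cite[Proposition 6.6]{MP}.

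By Frobenius reciprocity, the $\sgn$-eigenspace is $\operatorname{Hom}(\pi,S(W(\Q_2)^2))$. A supercuspidal representation splits off as a direct summand, so this is the full theta lift of $\pi$ to $\Or_W(\Q_2)$. The full theta lift of a supercuspidal representation is irreducible or zero, in any residue characteristic \cite[Chapitre 3, IV.4]{MVW}. Hence the eigenspace is generated by any of its nonzero vectors.
\end{proof}

\begin{proposition}\label{prop:span}
Let $n\le3$. Every $F\in\cM(V)$ is a finite sum $\sum_\iota c_\iota F_{0,\iota}$ over proper embeddings. If $F\in\cM(V,\Q)$, then the $c_\iota$ can be chosen in $\Q$.
\end{proposition}

\begin{proof}
By the Hasse--Minkowski theorem we can write $W=V\oplus N$, with $N$ negative definite of dimension $14-n\ge11$. Apply Lemma \ref{lem:basis} to $N(-1)$ and to the components of $\chi_5F$. It shows that $\chi_5F$ is the contraction of a constant vector $\varphi\in S(V^2)\otimes S(N^2)=S(W^2)$.

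Contraction is equivariant, and $\chi_5F$ transforms with the character $\sgn$. So we may replace $\varphi$ by its projection to the $\sgn$-eigenspace. By Lemma \ref{lem:howe}, $\varphi$ is then a combination of vectors $\gamma\varphi_0$. The contraction of $\gamma\varphi_0$ is $\chi_5F_{0,\iota}$ with $\iota=\gamma^{-1}|_V$. The last assertion holds because the forms $\chi_5F_{0,\iota}$ have rational Fourier coefficients.
\end{proof}

Cuspidality is a condition on Fourier coefficients. So the proposition also shows that $\cM(V)=\cM(V,\Q)\otimes\C$.

\subsection{Proof of Theorems \ref{thm:B} and \ref{thm:C}}
Theorem \ref{thm:B} follows from Proposition \ref{prop:span}, the seesaw identity \eqref{eq:seesaw} and Theorem \ref{thm:A}.

For Theorem \ref{thm:C}, note that the contraction of $F$ to $U$ lies in $\cM(U,\Q)$. By \eqref{eq:seesaw} we may assume $V=U$. By Proposition \ref{prop:span} it suffices to treat $F=F_{0,\iota}$ with $\iota$ proper. Extend $h$ by the identity on $(\iota U)^\perp$ to an element $\iota(h)\in\SO_W(\A_f)$. Write $\iota(h)=\gamma k$ with $\gamma\in\SO_W(\Q)$ and $k\in K_\Lambda$. Then $F_{0,\iota}(\tau)(h^{-1}x)=F_{0,\gamma^{-1}\iota}(\tau)(x)$. On the Shimura variety we have $[\gamma^{-1}\iota z_U,1]=[\iota z_U,\iota(h)]$. Since $\lambda$ is defined over $\Q$, Shimura reciprocity gives $\lambda(\iota z_U)\in\sH$ and
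\begin{equation}\label{eq:cm}
\Phi(z_U,h,F_{0,\iota})=\frac2\pi D\bigl(\lambda(\gamma^{-1}\iota z_U)\bigr)=\frac2\pi D\bigl(\lambda(\iota z_U)^{\sigma(h)}\bigr).
\end{equation}
As $\iota z_U\notin Z$, this value of $\lambda$ is different from $0$, $1$ and $\infty$.\qed

\section{Siegel modular forms and the Bloch group}\label{sec:bloch}

Let $M(V)$ be the $\Q$-span of the forms $f_{1,\iota}$ and $f_{2,\iota}$ for proper $\iota:V\to W$. By \eqref{eq:res},
\begin{equation}\label{eq:resiota}
\res F_{0,\iota}=f_{1,\iota}\wedge f_{2,\iota}.
\end{equation}
Hence $\res\cM(V,\Q)\subset\bigwedge^2M(V)$ for $n\le3$.

\begin{proposition}\label{prop:psi}
There is a linear map $\psi:M(U)\to\sH^\times\otimes\Q$ such that $\psi(f_{1,\iota})=\lambda(\iota z_U)$ and $\psi(f_{2,\iota})=1-\lambda(\iota z_U)$ for all proper $\iota$.
\end{proposition}

The seesaw identity only controls absolute values, so we first study arguments.

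\subsection{The phase of a Borcherds product}
Let $\Psi$ be a Borcherds product of integral weight for a lattice $L$, on one component of the Grassmannian. For a rational vector $a$ with $Q(a)>0$, let $\mathbb B_a$ be the set of vectors $\fz=a+iy$ over this component, where $y$ is real, $y\perp a$ and $Q(y)=Q(a)$. It is a real hyperbolic space.

A divisor $x^\perp$ can meet $\mathbb B_a$ only if $x\perp a$, and then $(x,\fz)$ is purely imaginary on $\mathbb B_a$. Near a point of $\mathbb B_a$, write $\Psi$ as a product of powers of such linear forms and a holomorphic unit. The argument of the unit defines a continuous function $\mathbb B_a\to\R/\frac\pi2\Z$, which we call the \emph{phase} of $\Psi$. Its restriction to a subspace is the phase of the quasi-pullback.

A \emph{rational ray} is a path $y=t\ell+\ell'/t$, $t\to\infty$, in some $\mathbb B_a$. Here $\ell,\ell'\in a^\perp$ are rational and isotropic, with $(\ell,\ell')=Q(a)$. If $y$ is proportional to a rational vector, then the geodesic from $y$ to any rational isotropic line in $a^\perp$ is a rational ray.

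\begin{lemma}\label{lem:phase}
Suppose that $L$ contains $II_{2,2}$ and that $L'/L$ is anisotropic. Then the phase of $\Psi$ has a limit along every rational ray, and all these limits are congruent modulo $\pi\Q$.
\end{lemma}

\begin{proof}
Every primitive isotropic $\ell\in L$ satisfies $(\ell,L)=\Z$. By Eichler's criterion, all such vectors are equivalent under the discriminant kernel. As the multiplier of $\Psi$ has finite order, it suffices to consider rays with a fixed $\ell$. Along such a ray $(\ell,\fz)$ is purely imaginary, and for $x\perp\ell$ we have
\[
\frac{(x,\fz)}{(\ell,\fz)}=\frac{(x,\ell')-it\,(x,a)}{Q(a)}.
\]
Use \eqref{eq:prod} for a Weyl chamber whose closure contains the direction of the ray. The argument of $\mathbf e_\varrho$ is constant and lies in $\pi\Q$. The product of the factors with $(x,a)\ne0$ tends to $1$.

For each of the finitely many remaining factors, $\mathbf e_x$ is a constant root of unity along the ray. If $\mathbf e_x\ne1$, then $\arg(1-\mathbf e_x)\in\pi\Q$. If $\mathbf e_x=1$, then $1-\mathbf e_x$ is one of the linear forms above times a unit, and on the ray this unit is the real number $-2\pi i/(\ell,\fz)$. So the limit is congruent to $\arg C$.
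\end{proof}

For $\lambda$ these limits lie in $\pi\Q$. Indeed, there are rational rays that lie in $Z_2$ but not in $Z_1\cup Z_3$, and $\lambda=1$ on them. The same holds for $1-\lambda$, using $Z_1$.

\begin{proof}[Proof of Proposition \ref{prop:psi}]
Suppose that $\sum_jn_j\,g_{j,\iota_j}=0$, with $n_j\in\Z$, $g_j\in\{f_1,f_2\}$ and $\iota_j$ proper. Let $\lambda_j$ be $\lambda$ or $1-\lambda$ accordingly, and put $\alpha_j=\lambda_j(\iota_jz_U)$. We must show that $\prod\alpha_j^{n_j}$ is a root of unity. By \eqref{eq:seesaw} and Proposition \ref{prop:lambda} it has absolute value $1$. It remains to show that $\sum n_j\arg\alpha_j\in\pi\Q$.

Let $L_0=A_1(-1)\oplus A_2(-1)$ and $N_0=L_0\otimes\Q$. Then $\Lambda\oplus L_0$ has anisotropic discriminant form. One component of the theta series of $L_0(-1)$ is
\[
\theta_\mu=6\,\eta(4\tau)^2\eta(3\tau)^3\big/\eta(2\tau)\eta(\tau),
\]
which has no zeros. Averaging $\phi_\mu/\theta_\mu$ over the metaplectic group gives a weakly holomorphic form $\epsilon$ of weight $-3/2$ for $L_0$ with
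\[
\sum_{y\in N_0}\epsilon(\tau)(y)\,e(-Q(y)\tau)=1.
\]
By \cite{McG} we may take $\epsilon$ with rational coefficients.

Let $m$ be a sufficiently divisible positive integer, and consider $\Psi_j=\Psi(m\,g_j\otimes\epsilon)$ for the lattice $\Lambda\oplus L_0$. Up to constants, its quasi-pullback to $W$ is $\lambda_j^m$. Its quasi-pullback to $\iota_jU\oplus N_0$ is $\Psi_j'=\Psi(m\,g_{j,\iota_j}\otimes\epsilon)$.

The space $U\oplus N_0$ is indefinite of dimension five, so it contains an isotropic vector $\ell$. Choose $a\in U\setminus\{0\}$ orthogonal to $\ell$, and represent $z_U$ by a vector $a+iy$. Let $R$ be the rational ray in $U\oplus N_0$ from $y$ to $\Q\ell$. Let $R_j$ be a rational ray in $W$ that starts at $\iota_j(a+iy)$.

Inside $W\oplus N_0$, the rays $R$ and $R_j$ start at the same point. By Lemma \ref{lem:phase}, the phase of $\Psi_j$ changes by the same amount along both, modulo $\pi\Q$. Along $R_j$ the change is congruent to $-m\arg\alpha_j$. Along $R$ it is the change $\Delta_j$ of the phase of $\Psi'_j$. Our relation makes $\prod_j(\Psi_j')^{n_j}$ constant, so $\sum n_j\Delta_j=0$. Hence $\sum n_j\arg\alpha_j\in\pi\Q$.
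\end{proof}

\subsection{Proof of Theorem \ref{thm:D}}
Write $F=\sum c_\iota F_{0,\iota}$ as in Proposition \ref{prop:span}, and put
\[
\xi(F)=\sum_\iota c_\iota\,[\lambda(\iota z_U)].
\]
Then (1) follows from \eqref{eq:cm}, and (2) follows from \eqref{eq:resiota} and Proposition \ref{prop:psi}. Two elements satisfying (1) and (2) differ by an element of $\cB(\sH)$ whose regulators all vanish. By Section \ref{sec:borel} they are equal. So $\xi$ is well defined, linear and unique. If $F$ is holomorphic, then $\res F=0$, and hence $\xi(F)\in\cB(\sH)$.

We turn to surjectivity. Fix a lattice $P\subset U$ and a nonempty finite set $\Sigma$ of primes. Let $K=\prod K_p\subset\SO_U(\A_f)$ be compact open, with $K_p=\SO(P_p)$ for $p\notin\Sigma$. Let $\sH_K$ be the corresponding field, with group $C_K=\SO_U(\Q)\backslash\SO_U(\A_f)/K$ over $\sk$. These fields exhaust $\sH$, and $\dim\cB(\sH_K)=|C_K|$.

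If $F\in\cM(U,\Q)$ is holomorphic and $K$-invariant, then $\xi(F)\in\cB(\sH_K)$ by (1). Such forms span all holomorphic $K$-invariant forms over $\C$, because both conditions are defined over $\Q$. So it suffices to show that the functionals $F\mapsto\Phi(z_U,h,F)$, $h\in C_K$, are linearly independent on the holomorphic $K$-invariant forms.

Suppose that $\sum_ha_h\Phi(z_U,h,\cdot)=0$ on this space. For $K$-invariant $\varphi\in S(U^2)$ consider the cusp form
\[
\Theta(\tau,\varphi)=\sum_{h\in C_K}\bar a_h\sum_{x\in U^2}\varphi(h^{-1}x)\,\delta_{z_U}(x)\,e(\tr Q(x)\tau)
\]
of weight two. Let $L$ be a $K$-stable even lattice. Let $(\varphi_j)$ be a real orthonormal basis of the $K$-invariants in $\C[(L'/L)^2]$. Applied to $F=\sum_j\Theta(\cdot,\varphi_j)\varphi_j$, our relation says that the Petersson norms of the $\Theta(\cdot,\varphi_j)$ add up to zero. Hence $\Theta(\cdot,\varphi)=0$ for all $K$-invariant $\varphi$.

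Fix $h_0\in C_K$ and a basis $x^0\in U^2$ of $U$. The map $g\mapsto gx^0$ identifies $\Or_U(\A_f)$ with the closed set $\{x:Q(x)=Q(x^0)\}$ in $U(\A_f)^2$. Put $\tilde K=\prod_{p\in\Sigma}K_p\times\prod_{p\notin\Sigma}\Or(P_p)$. Choose a $K$-invariant $\varphi$ whose restriction to this set is the characteristic function of $h_0^{-1}\tilde K$.

If $\gamma\in\Or_U(\Q)$ and $h^{-1}\gamma\in h_0^{-1}\tilde K$, then $\det\gamma=1$ because $\Sigma\neq\emptyset$. Thus $h=h_0$ in $C_K$. So the Fourier coefficient of index $Q(x^0)$ of $\Theta(\cdot,\varphi)$ is a positive multiple of $\bar a_{h_0}\delta_{z_U}(x^0)$. It follows that $a_{h_0}=0$.\qed

\subsection{Steinberg relations}
Let $1\le n\le3$, and let $\mathcal K$ be the field of modular functions of all levels on a component of $\D_V$.

\begin{corollary}\label{cor:K2}
There is a linear map $\psi:M(V)\to\mathcal K^\times\otimes\Q$ with $\Phi_1(\cdot,f)=-4\log|\psi(f)|$ away from the special divisors, and with the following property. If $F\in\cM(V,\Q)$ and $\res F=\sum_ig_i\wedge g_i'$ with $g_i,g_i'\in M(V)$, then
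\[
\sum_i\{\psi(g_i),\psi(g_i')\}=0\qquad\text{in }K_2(\mathcal K)\otimes\Q.
\]
\end{corollary}

\begin{proof}
Put $\psi(f_{1,\iota})=\lambda\circ\iota$ and $\psi(f_{2,\iota})=1-\lambda\circ\iota$. By \eqref{eq:seesaw}, a linear relation between the $f_{i,\iota}$ gives a product of absolute value $1$, hence a constant. Evaluate it at a CM point outside the relevant divisors. By Proposition \ref{prop:psi}, the constant is a root of unity. So $\psi$ is well defined. By Proposition \ref{prop:span} and \eqref{eq:resiota}, the sum equals $\sum c_\iota\{\lambda\circ\iota,1-\lambda\circ\iota\}=0$.
\end{proof}

\section{An example}

Choose $x_1\in\mu_1$ and $x_2\in\mu_2$ with $(x_1,x_1)=(x_2,x_2)=1$ and $(x_1,x_2)=-\frac12$. For instance, add two orthogonal vectors of norm $2$ in $II_{2,2}$ to suitable minimal vectors of $D_4(-1)'$. Let $z$ be the plane they span, a CM point for $\Q(\sqrt{-3})$. Every vector of $\Lambda'\setminus\Lambda$ has a non-integral product with $x_1$ or $x_2$, so $z\notin Z$.

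The rotation $\sigma_{x_1}\sigma_{x_2}$ fixes $z$ and permutes $Z_1,Z_2,Z_3$ cyclically. Hence $\lambda(z)=1/(1-\lambda(z))$, that is, $\lambda(z)=e^{\pm\pi i/3}$. For the appropriate orientation, Theorem \ref{thm:A} gives
\[
\lim_{T\to\infty}\int_{\cF_T}\frac{\vartheta(\tau,\varphi_0;\delta_z)}{\chi_5(\tau)}\,\frac{du\,dv}{\det v}
=\frac2\pi D(e^{\pi i/3})=\frac{3\sqrt3}{2\pi}\,L(\chi_{-3},2).
\]

\end{document}
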